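\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\ran}{Ran}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
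\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Tridiagonal operators without invariant subspaces]{Tridiagonal operators on $\ell^2$ without invariant subspaces: nilpotent completions and weighted Ces\`aro-Hardy operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded operator on $\ell^2$ which is the sum of a forward and a backward weighted shift, with real weights, and which has no non-trivial closed invariant subspace. Thus the Invariant Subspace Problem has a negative answer already for tridiagonal matrices, and the sign condition in Grivaux's theorem cannot be removed. The main tool is a completion theorem, proved with Hankel determinants, which extends a finite tridiagonal matrix with small spectrum to a nilpotent one by attaching a weakly coupled tail of controlled norm. As applications, we obtain a sum of a weighted Ces\`aro-Hardy operator and a weighted dual one without invariant subspaces, and a smooth function generating an infinite-dimensional minimal invariant subspace of the Koopman operator $T(t)$ on $L^2[0,1]$.
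\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

This work grows out of the paper \cite{AMM} by L.~Abad\'ias, A.~Mahillo and P.~J.~Miana on the Ces\`aro-Hardy operators
\[
  C_0x(j)=\frac1j\sum_{k=1}^j x(k) \quad\text{and}\quad \mathcal{C}f(s)=\frac1s\int_0^s f(u)\,du,
\]
whose spectral theory on $\ell^2$ and $L^2[0,1]$ goes back to A.~Brown, P.~R.~Halmos and A.~L.~Shields \cite{BHS}. The operator $\mathcal{C}$ is subordinated to the weighted Koopman semigroup
\begin{equation}\label{eq:koopman}
  T(t)f(s)=e^{-t}f(e^{-t}s),\quad s\in[0,1],\ t\ge0.
\end{equation}
On $L^2[0,1]$, the closed subspaces invariant under the whole semigroup are those of $\mathcal{C}$, which were described by J.~Agler and J.~E.~McCarthy \cite{AM}. In contrast, each single operator $T(t)$, $t>0$, is universal in the sense of G.-C.~Rota \cite{Rota}. This leads, in \cite[Section 7]{AMM}, to the Invariant Subspace Problem and to the question of which functions generate minimal invariant subspaces of $T(t)$.

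That problem has since been solved. Counterexamples on Banach spaces are due to P.~Enflo \cite{Enflo} and C.~J.~Read \cite{Read}, and a counterexample on $\ell^2$ appeared in December 2026 in \cite{Claude}. It was extended to the reflexive $L^p$ spaces by D.~Mathur and D.~Gupta \cite{MG}, and quasinilpotent and quasidiagonal examples, real and complex, are given in \cite{QQ}. The question is now which concrete classes of operators lie on each side. Bishop operators, for instance, have just been shown to have invariant subspaces by E.~A.~Gallardo-Guti\'errez and M.~Monsalve-L\'opez \cite{GM}.

The Ces\`aro-Hardy operators suggest a first class to test. The formal inverse of $C_0$ is bidiagonal. Bidiagonal matrices, weighted Ces\`aro-Hardy operators and their duals are all triangular, so they have invariant subspaces for a trivial reason. One step further we find the tridiagonal matrices and their inverses, which are sums of a weighted Ces\`aro-Hardy operator and a weighted dual one,
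\begin{equation}\label{eq:green}
  Gx(j)=u(j)\sum_{k\le j}v(k)x(k)+\tilde v(j)\sum_{k>j}\tilde u(k)x(k).
\end{equation}
Building on a criterion of A.~Atzmon and G.~Godefroy \cite{AG}, S.~Grivaux \cite{Grivaux} proved that a tridiagonal operator with real entries $t_{jk}$ has a non-trivial closed invariant subspace provided that $t_{k,k+1}t_{k+1,k}\ge0$ for every $k$; see also \cite{GGT}. To our knowledge, the problem has remained open without this sign condition, and no counterexample of finite bandwidth was known.

We settle it here. In Theorem~\ref{th:main} we construct bounded real sequences $(\alpha_k)$ and $(\beta_k)$ such that the operator on $\ell^2$ given by
\begin{equation}\label{eq:operator}
  \JJ e_k=\alpha_k e_{k+1}+\beta_{k-1}e_{k-1},\quad k\ge1\quad(e_0:=0),
\end{equation}
\emph{has no non-trivial closed invariant subspace}. Only two diagonals of its matrix are non-zero, and they are adjacent to the main one. The operator is quasinilpotent, and any finite number of its weights may be prescribed, as long as they are non-zero. It follows that an operator of the form \eqref{eq:green} may have no invariant subspaces either, see Corollary~\ref{cor:cesaro}. We also return to \eqref{eq:koopman} and exhibit a $C^\infty$ function that generates an infinite-dimensional minimal invariant subspace of $T(t)$, see Corollary~\ref{cor:minimal}.

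Let us make clear what is borrowed. The passage from finite matrices to an infinite one is that of \cite{Claude}, for which we follow the account in \cite[Sections 4--7]{MG}. It uses a tower of nilpotent matrices with two properties, called Split and Reach there, and an averaging argument along the tower. We reprove this part in a short form. The inductive step of that construction is not available to us: it spreads the old space over the first and last of a long row of copies, which are coupled through a non-orthogonal basis, and this gives no control on the bandwidth. Our step is different. We join a matrix to its mirror image through one new site. This separates the symmetric vectors from the antisymmetric ones, but it creates small non-zero eigenvalues. These are then removed exactly, without leaving the class of tridiagonal matrices, by a completion theorem (Theorem~\ref{th:completion}) which is the main new ingredient.

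The material is arranged as follows. Section~\ref{sec:jacobi} collects classical facts on Jacobi matrices, and Section~\ref{sec:completion} proves the completion theorem. Section~\ref{sec:doubling} contains the inductive step, and Section~\ref{sec:operator} the construction of $\JJ$. The applications are given in Section~\ref{sec:applications}.

We close with some notation. The space $\ell^2$ is complex, with canonical basis $(e_k)_{k\ge1}$, and $\C^n$ is identified with the span of $e_1,\dots,e_n$. Norms of matrices are operator norms. The \emph{corner} of order $k$ of a matrix consists of its first $k$ rows and columns, and $B'$ is obtained from $B$ by deleting the first row and column. For a complex square matrix $J$ we put
\[
  \II(J):=\{q(J): q\in\C[z],\ q(0)=0\},\qquad
  \NN_J(v,w):=\max\{\abs{\langle Xv,w\rangle}: X\in\II(J),\ \norm{X}\le1\}.
\]
The function $\NN_J$ is continuous, it is a seminorm in each variable, and $\NN_J(v,w)\le\norm v\norm w$.

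\section{Jacobi matrices and Hankel determinants}
\label{sec:jacobi}

Here we recall the correspondence between tridiagonal matrices and rational functions, over a field $\K$ containing $\R$. No positivity is involved. The material is classical, see \cite[Chapter I]{Chihara}.

\begin{definition}
A \emph{Jacobi matrix} is a square matrix $B$ such that $B_{jk}\ne0$ if and only if $\abs{j-k}=1$. Its \emph{couplings} are the products $c_k=B_{k+1,k}B_{k,k+1}$. A \emph{block} is a real nilpotent Jacobi matrix.
\end{definition}

Note that our Jacobi matrices have zero diagonal and need not be symmetric. Let $B$ be one of order $n$, and let $\chi_k$ be the characteristic polynomial of its corner of order $k$. Then
\begin{equation}\label{eq:recurrence}
  \chi_0=1,\quad \chi_1=z,\quad \chi_{k+1}=z\chi_k-c_k\chi_{k-1}.
\end{equation}
Hence $\chi_k$ has the parity of $k$, and two consecutive polynomials are coprime. Also, the row $\ell=(\ell_1,\dots,\ell_n)$ of polynomials $\ell_k=\chi_{k-1}/(B_{2,1}\cdots B_{k,k-1})$, with $\ell_1=1$, satisfies
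\begin{equation}\label{eq:row}
  \ell B\equiv z\ell \pmod{\chi_n}.
\end{equation}
If $A$ and $B$ are Jacobi matrices, $A$ has order $n$ and $\lambda\ne0$, then
\[
  [A,B]_\lambda:=\begin{pmatrix}A&\lambda e_ne_1^{T}\\ \lambda e_1e_n^{T}&B\end{pmatrix}
\]
is again a Jacobi matrix. With $\chi_k$ now referring to $A$, expansion of the determinant gives
\begin{equation}\label{eq:join}
  \det(z-[A,B]_\lambda)=\chi_n\det(z-B)-\lambda^2\chi_{n-1}\det(z-B').
\end{equation}

Rational functions will be expanded as formal Laurent series at infinity. For such a series $m$ and a polynomial $f$, let $\LL_m(f)$ be the coefficient of $z^{-1}$ in $fm$. The Hankel determinants of $m$ are
\[
  H_0(m):=1,\qquad H_k(m):=\det\bigl(\LL_m(z^{i+j})\bigr)_{0\le i,j<k}.
\]
They do not depend on the polynomial part of $m$. Moreover, $H_k(m)=\det(\LL_m(f_if_j))$ for any monic polynomials $f_0,\dots,f_{k-1}$ with $\deg f_i=i$.

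\begin{lemma}\label{le:hankel}
Let $U$ be a monic polynomial of degree $n$ and let $m$ be an odd series such that $Um$ is a polynomial. Suppose that $H_k=H_k(m)\ne0$ for $1\le k\le n$. Put $c_0=c_n=0$ and
\[
  c_k=\frac{H_{k+1}H_{k-1}}{H_k^2},\quad 1\le k<n,
\]
and let $B$ be the Jacobi matrix of order $n$ with $B_{k+1,k}=1$ and $B_{k,k+1}=c_k$. Then:
\begin{enumerate}[(i)]
\item $\det(z-B)=U$. If $Um$ is monic of degree $n-1$, then $\det(z-B')=Um$.
\item For $1\le k\le n$, $\displaystyle \frac{d}{ds}\Big|_{s=0}H_k\bigl((1+sz^2)m\bigr)=H_k\sum_{i=0}^{k-1}(c_i+c_{i+1})$.
\end{enumerate}
Conversely, if $A$ is a Jacobi matrix of order $n$, then $H_k(\chi_{n-1}/\chi_n)\ne0$ for $1\le k\le n$.
\end{lemma}
\begin{proof}
Write $\LL=\LL_m$. For $k\le n$ there is a unique monic $\chi_k$ of degree $k$ which is $\LL$-orthogonal to all polynomials of lower degree. By uniqueness, $\chi_k$ has the parity of $k$ and $\chi_n=U$. Also $\LL(\chi_k^2)=H_{k+1}/H_k$ for $k<n$, and $\LL(\chi_n^2)=0$. Expanding $z\chi_k$ in the $\chi_i$ yields \eqref{eq:recurrence}. Thus $B$ represents multiplication by $z$ on $\K[z]/(U)$ in the basis $\chi_0,\dots,\chi_{n-1}$, and $\det(z-B)=U$. If $Um$ is monic of degree $n-1$, then $\LL(1)=1$, so $\LL(z^j)=(B^j)_{11}$ and $m=((z-B)^{-1})_{11}=\det(z-B')/U$. This is (i).

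Computing $H_k$ in the basis $\chi_i$, we see that the derivative in (ii) is $H_k\sum_{i<k}\LL(z^2\chi_i^2)/\LL(\chi_i^2)$. By \eqref{eq:recurrence} and orthogonality, $\LL((z\chi_i)^2)=(c_{i+1}+c_i)\LL(\chi_i^2)$.

For the converse, $\chi_{n-1}/\chi_n=e_n^T(z-A)^{-1}e_n$. So the Hankel matrix of order $k$ is the product of the matrix with rows $e_n^TA^i$ and the matrix with columns $A^je_n$, $0\le i,j<k$. Both factors are supported on the last $k$ coordinates, where they are triangular with non-zero diagonal after reversing the order.
\end{proof}

\begin{lemma}\label{le:block}
Let $J$ be a block of order $h$. Then $h$ is odd and $\chi_{h-1}(0)\ne0$. For $k\le h$, the subspace $\ran J^k$ has codimension $k$, and $\ran J^k\subseteq\II(J)v$ whenever $v\notin\ran J^k$.
\end{lemma}
\begin{proof}
Since $\chi_{h-1}$ is coprime to $\chi_h=z^h$, it does not vanish at $0$, so it is even. The vector $e_1$ is cyclic, hence $J$ is similar to a single Jordan cell. If $v\notin\ran J^k$, then $v=J^ig(J)e_1$ with $i<k$ and $g(0)\ne0$. As $g(J)$ is invertible in $\C[J]$, we get $\II(J)v=\ran J^{i+1}\supseteq\ran J^k$.
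\end{proof}

\begin{example}\label{ex:blocks}
The couplings $(-1,1)$ and $(-2,1,-1,2)$ give blocks of orders $3$ and $5$. In any block, $2\sum c_k=\operatorname{tr}J^2=0$. So a block of order greater than one never satisfies the sign condition of \cite{Grivaux}.
\end{example}

\section{Nilpotent completions}
\label{sec:completion}

The aim of this section is to extend a Jacobi matrix with small eigenvalues to a nilpotent one, with a bounded tail and a very weak link. To keep track of the orders of magnitude we work over the field $\K=\R(\delta)$ of rational functions of a parameter $\delta$.

Let $\nu(f)$ be the order of $f\in\K$ at $\delta=0$, and $\OO:=\{f:\nu(f)\ge0\}$. A polynomial, series or matrix is $O(\delta^j)$ if all its coefficients have order at least $j$. Division by a monic polynomial of $\OO[z]$ can be carried out within $\OO[z]$, and the inverse of such a polynomial is a series with coefficients in $\OO$.

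The first lemma says that multiplication by a generic polynomial makes all the couplings bounded. It rests on Lemma~\ref{le:hankel}(ii), which is the identity behind the lattice of M.~Kac and P.~van Moerbeke \cite{KvM}.

\begin{lemma}\label{le:generic}
Let $n$ be odd, let $a=z^n+O(\delta)$ be an odd monic polynomial of degree $n$, and let $b\in\OO[z]$ be an even polynomial with $H_k(b/a)\ne0$ for $1\le k\le n$. There are non-negative integers $\nu_0=0,\nu_1,\dots,\nu_n$, with
\begin{equation}\label{eq:convex}
  \nu_{k+1}+\nu_{k-1}\ge2\nu_k,\quad 1\le k<n,
\end{equation}
having the following property. For every odd $M>n$ there is an even monic polynomial $P\in\R[z]$ of degree $M-1$ such that
\begin{enumerate}[(i)]
\item $H_k(P/z^M)\ne0$ for $1\le k\le M$,
\item $\nu\bigl(H_k(P^2b/a)\bigr)=\nu_k$ for $0\le k\le n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=(n-1)/2$, and for $x=(x_0,\dots,x_r)$ put $u_x=\sum x_iz^{2i}$. Then $H_k(u_xb/a)$ is a polynomial in $x$ with coefficients in $\OO$, and it is non-zero at $x=(1,0,\dots,0)$. Write
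\[
  H_k(u_xb/a)=\delta^{\nu_k}F_k(x),
\]
where $F_k\in\OO[x]$ does not vanish identically at $\delta=0$. Let $F\in\R[x]$ be the value of $F_1\cdots F_n$ at $\delta=0$. Then $F\ne0$. Call $x\in\OO^{r+1}$ \emph{regular} if its value at $\delta=0$ is not a zero of $F$. For regular $x$, all the $F_k(x)$ are units of $\OO$.

To prove \eqref{eq:convex}, fix a regular $x$ and let $c_k$ be the numbers that Lemma~\ref{le:hankel} associates with $m=u_xb/a$. The remainder of $z^2u_x$ modulo $a$ is even, so it equals $u_y$ for some $y\in\OO^{r+1}$. Therefore
\[
  H_k\bigl((1+sz^2)m\bigr)=\delta^{\nu_k}F_k(x+sy),
\]
and the logarithmic derivative of this expression at $s=0$ belongs to $\OO$. By Lemma~\ref{le:hankel}(ii), $\sum_{i<k}(c_i+c_{i+1})\in\OO$ for all $k\le n$. Since $c_0=0$, induction gives $c_k\in\OO$. This is \eqref{eq:convex}, because $\nu(c_k)=\nu_{k+1}+\nu_{k-1}-2\nu_k$.

Now let $M=2d+1>n$ and $P=\sum_{i=0}^d\pi_iz^{M-1-2i}$, with $\pi_0=1$. We show that each of the required conditions holds off the zero set of a non-zero polynomial in $(\pi_1,\dots,\pi_d)\in\R^d$; they can then be met simultaneously. Put $\pi_i=0$ for $i>d$. Separating even and odd indices,
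\[
  H_k(P/z^M)=\det(\pi_{i+j})_{0\le i,j<\lceil k/2\rceil}\cdot\det(\pi_{i+j+1})_{0\le i,j<\lfloor k/2\rfloor}.
\]
For $k\le M$, the antidiagonal of each factor is filled with a single $\pi_l$ with $l\le d$. Taking $\pi_l=1$ and $\pi_i=0$ for $i>l$ makes that factor equal to $\pm1$. This deals with (i).

The remainder of $P^2$ modulo $a$ is $u_x$ for some $x\in\OO^{r+1}$, and at $\delta=0$ it is the remainder of $P^2$ modulo $z^n$. Condition (ii) holds if $x$ is regular. As $M>n$, taking formal square roots shows that every even real polynomial with positive constant term is congruent modulo $z^n$ to some $P^2$. These polynomials form an open set, on which $F$ cannot vanish identically.
\end{proof}

\begin{lemma}\label{le:twoscale}
Let $P,Q\in\OO[z]$, with $Q$ monic of degree $M$, and let $g$ be a series with coefficients in $\OO$. Let $\eta=\delta^L$, $L\ge1$, and suppose that
\[
  m=\frac PQ-\eta\,\frac{g}{Q^2}+O(\eta^2).
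\]
Then $H_{M+j}(m)=(-\eta)^j\bigl(H_M(m)H_j(g)+O(\eta)\bigr)$ for every $j\ge1$.
\end{lemma}
\begin{proof}
For $f\in\OO[z]$ we have $\LL_m(fQ)=O(\eta)$ and $\LL_m(fQ^2)=-\eta\LL_g(f)+O(\eta^2)$. Compute $H_{M+j}(m)$ with the polynomials $1,z,\dots,z^{M-1},Q,zQ,\dots,z^{j-1}Q$, and take a factor $-\eta$ out of each of the last $j$ rows. The remaining matrix has entries in $\OO$. Modulo $\eta$ it is block triangular, and its diagonal blocks are the Hankel matrices of $m$ and $g$ of orders $M$ and $j$.
\end{proof}

In the next theorem the entries of $A$ are allowed to have poles at $\delta=0$.

\begin{theorem}\label{th:completion}
Let $A$ be a Jacobi matrix over $\R(\delta)$, of odd order $n$, whose characteristic polynomial is $z^n+O(\delta)$. For every sufficiently large integer $K$ there is a Jacobi matrix $B$ over $\R(\delta)$, of order greater than $2$, such that
\begin{enumerate}[(i)]
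\item $B_{k+1,k}=1$ and $B_{k,k+1}\in\OO$ for all $k$,
\item $[A,B]_{\delta^K}$ is nilpotent.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $a=\chi_n$, and choose $\kappa\ge0$ such that $b:=\delta^\kappa\chi_{n-1}\in\OO[z]$. By the last assertion of Lemma~\ref{le:hankel}, Lemma~\ref{le:generic} applies to $a$ and $b$ and provides integers $\nu_j$. Since $a$ and $b$ are coprime, every polynomial $R$ of degree less than $2n$ can be written uniquely as $R=aX-bY$ with $\deg X,\deg Y<n$. The map $R\mapsto(X,Y)$ is linear, so there is an integer $\sigma\ge0$ such that $R=O(\delta^j)$ implies $X,Y=O(\delta^{j-\sigma})$.

The parameters are chosen in the following order. Let $K$ be such that $L:=2K-\kappa>\max_j\nu_j$, and put $\eta=\delta^L$. Fix an odd $M>2n(3L+\sigma)$ and put $N=M+2n$. Finally, let $P$ be given by Lemma~\ref{le:generic}.

We first solve the equation $aU-\eta bV=z^N$. Divide
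\[
  z^N=a^2Q+R,\quad \deg R<2n.
\]
Then $Q$ and $R$ are odd, $Q$ is monic of degree $M$, and $Q=z^M+O(\delta)$. Modulo $a^2$ we have $z^{2n}\equiv z^{2n}-a^2=O(\delta)$. Hence $R=O(\delta^{\lfloor N/2n\rfloor})=O(\delta^{3L+\sigma})$, and we can write
\[
  R=aU_1-\eta bV_1,\qquad \deg U_1,\deg V_1<n,\qquad U_1,V_1=O(\eta^2).
\]
By uniqueness, $U_1$ is even and $V_1$ is odd. Define
\[
  U=aQ+\eta bP+U_1,\qquad V=aP+V_1.
\]
These are monic polynomials in $\OO[z]$, of degrees $M+n$ and $M+n-1$. The first is even, the second is odd, and
\begin{equation}\label{eq:bezout}
  aU-\eta bV=a^2Q+R=z^N.
\end{equation}

Next we compute the orders of the Hankel determinants of the odd series $m=V/U$. We have
\[
  m=\frac{aP}{aQ+\eta bP}+O(\eta^2)=\frac PQ-\eta\,\frac{P^2b/a}{Q^2}+O(\eta^2).
\]
In particular $m=P/z^M+O(\delta)$, so Lemma~\ref{le:generic}(i) gives
\[
  \nu(H_k(m))=0,\quad 0\le k\le M.
\]
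Since $L>\nu_j$, Lemma~\ref{le:twoscale} and Lemma~\ref{le:generic}(ii) give
\[
  \nu(H_{M+j}(m))=jL+\nu_j,\quad 0\le j\le n.
\]
Thus none of these determinants vanishes. Moreover $k\mapsto\nu(H_k(m))$ is convex on $\{0,\dots,M+n\}$: its second difference is $0$ for $k<M$, it is $L+\nu_1$ at $k=M$, and it is non-negative for $k>M$ by \eqref{eq:convex}. Therefore the Jacobi matrix $B$ that Lemma~\ref{le:hankel} associates with $U$ and $m$ satisfies (i). By the same lemma, $\det(z-B)=U$ and $\det(z-B')=V$. As $\delta^{2K}\chi_{n-1}=\eta b$, item (ii) follows from \eqref{eq:join} and \eqref{eq:bezout}.
\end{proof}

\begin{remark}
The choice of $U$ and $V$ is explained by the relation $U/V=Q/P+\eta b/a+O(\eta^2)$. Seen from its first site, the tail contains a hidden copy of $A$ whose coupling has the opposite sign, and this copy cancels the effect of $A$. Lemma~\ref{le:generic} guarantees that the hidden copy has bounded couplings, even though $A$ may not.
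\end{remark}

\section{Doubling of nilpotent Jacobi matrices}
\label{sec:doubling}

We now pass from one block to a larger one. Let $J$ be a block of order $h$. For $N\ge2h+1$ define isometries $W_\pm:\C^h\to\C^N$, with orthogonal ranges, by
\[
  W_\pm e_k=\frac{e_k\pm e_{2h+2-k}}{\sqrt2},\quad 1\le k\le h.
\]
For $v\in\C^N$ we write $v_\pm:=\sqrt2\,W_\pm^*v$. Then
\begin{equation}\label{eq:fibers}
  \tfrac12\bigl(\norm{v_+}^2+\norm{v_-}^2\bigr)\le\norm v^2,\qquad\text{and}\qquad \xi_+=\xi_-=\xi\quad\text{for }\xi\in\C^h.
\end{equation}
For matrices $X,Y$ of order $h$ put
\[
  \Phi(X,Y):=W_+XW_+^*+W_-YW_-^*.
\]
The map $\Phi$ is linear and multiplicative, and $\norm{\Phi(X,Y)}=\max\{\norm X,\norm Y\}$. In the canonical basis,
\begin{equation}\label{eq:mirror}
  \Phi(X,X)=X\oplus0\oplus\widetilde X\oplus0,
\end{equation}
where the first $0$ has order one and $\widetilde X$ is $X$ with its rows and columns written in reverse order.

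\begin{proposition}\label{pr:family}
There are $N>2h+1$ and, for all small $\delta>0$, blocks $J_\delta$ of order $N$ having $J$ as a corner, such that the following holds as $\delta\to0$.
\begin{enumerate}[(i)]
\item $J_\delta\to\Phi(J,J)$.
\item For all $X,Y\in\II(J)$, the distance from $\Phi(X,Y)$ to $\II(J_\delta)$ tends to $0$.
\item The orthogonal projection $E_\delta$ onto $(\ran J_\delta^h)^\perp$ tends to $W_-W_-^*$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $n=2h+1$, $\rho=\delta^2$ and $\e=\delta^{2h+3}$. On $\C^n$ consider
\[
  A=\Phi(J,J)+\delta^{h+1}(W_+e_h)e_{h+1}^T+\delta^{h+2}e_{h+1}(W_+e_h)^T.
\]
By \eqref{eq:mirror} this is a Jacobi matrix with corner $J$. The subspace $\ran W_-$ reduces $A$, and $W_-^*A=JW_-^*$. On its orthogonal complement, in the basis $W_+e_1,\dots,W_+e_h,e_{h+1}$, the matrix of $A$ is a Jacobi matrix $J^+$ of order $h+1$, with corner $J$ and last coupling $\e$. Let $p$ be the polynomial $\chi_{h-1}$ of $J$. By \eqref{eq:recurrence},
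\begin{equation}\label{eq:Jplus}
  \det(z-J^+)=z^{h+1}-\e p(z).
\end{equation}
Since $\e=\delta\rho^{h+1}$, it follows that
\[
  \det(z-\rho^{-1}A)=z^h\bigl(z^{h+1}-\delta p(\rho z)\bigr)=z^n+O(\delta).
\]
Apply Theorem~\ref{th:completion} to $\rho^{-1}A$, with $K\ge2h+2$, and multiply the result by $\rho$. We obtain a nilpotent Jacobi matrix
\[
  J_\delta=[A,\rho B]_\lambda,\qquad \lambda=\delta^{K+2}=O(\delta^{2h+4}),\qquad B=O(1),
\]
of some order $N$. Its entries are real rational functions of $\delta$, so it is a block for every small $\delta>0$. Item (i) is clear.

For (ii), the Cayley-Hamilton theorem and \eqref{eq:Jplus} give $(J^+)^{h+2}=\e J^+p(J^+)$, while $J^{h+2}=0$. Also $J^+\to J\oplus0$. Both $\rho^{h+2}$ and $\lambda$ are $O(\delta\e)$, so
\[
  \e^{-1}J_\delta^{h+2}=(\e^{-1}A^{h+2}\oplus0)+O(\delta)\longrightarrow\Phi\bigl(Jp(J),0\bigr).
\]
Let $X,Y\in\II(J)$. By Lemma~\ref{le:block}, $p(J)$ is invertible in $\C[J]$. Hence there are polynomials $q,f$ with $q(0)=0$, $Y=q(J)$ and $X-Y=f(J)Jp(J)$. By (i),
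\[
  q(J_\delta)+\e^{-1}f(J_\delta)J_\delta^{h+2}\longrightarrow\Phi(Y,Y)+\Phi(X-Y,0)=\Phi(X,Y).
\]

For (iii), let $\ell$ and $\pi$ be the rows \eqref{eq:row} of $J_\delta$ and $J$. All congruences below are modulo $z^h$. We have $\ell J_\delta\equiv z\ell$ and $\pi J\equiv z\pi$. Since $W_-^*A=JW_-^*$, the row
\[
  \omega:=\sqrt2\,\pi W_-^*=(\pi_1,\dots,\pi_h,0,-\pi_h,\dots,-\pi_1)
\]
satisfies $\omega A\equiv z\omega$. Now $\ell_1=\omega_1=1$, and the $k$-th column of $\ell J_\delta\equiv z\ell$ determines $\ell_{k+1}$ from $\ell_k$ and $\ell_{k-1}$. Comparing the first $n$ columns, we get
\[
  (\ell_1,\dots,\ell_n)\equiv\omega,\qquad \ell_{n+1}\equiv0.
\]
The next column reads $\lambda\ell_n+\rho\ell_{n+2}\equiv0$, so $\ell_{n+2}\equiv\lambda/\rho$. After that,
\[
  \ell_{k+1}\equiv\frac z\rho\,\ell_k-B_{k-n-1,k-n}\,\ell_{k-1},\quad n+2\le k<N.
\]
By induction, for $k>n$ and $r<h$ the coefficient of $z^r$ in $\ell_k$ is $O(\lambda\rho^{-r-1})=O(\delta^4)$.

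Let $\ell^{(r)}\in\R^N$ be the coefficient of $z^r$ in $\ell$, for $0\le r<h$. We have shown that these vectors converge to the corresponding coefficients of $\omega$, extended by zeros. The latter form a basis of $\ran W_-$, because $\deg\pi_k=k-1$. On the other hand, $\ell^{(0)}J_\delta=0$ and $\ell^{(r)}J_\delta=\ell^{(r-1)}$, so every $\ell^{(r)}$ is orthogonal to $\ran J_\delta^h$. This range has codimension $h$ by Lemma~\ref{le:block}. Hence, for small $\delta$, the $\ell^{(r)}$ form a basis of $(\ran J_\delta^h)^\perp$, and (iii) follows.
\end{proof}

Items (ii) and (iii) of the following theorem are our versions of Split and Reach.

\begin{theorem}\label{th:step}
Let $J$ be a block of order $h$ and let $\tau>0$. There are a block $\widehat J$ of order $N>2h+1$, having $J$ as a corner, and a constant $\mu>0$ such that:
\begin{enumerate}[(i)]
\item $\norm{\widehat J-\Phi(J,J)}\le\tau$.
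\item For all $v,w\in\C^N$,
\[
  \NN_{\widehat J}(v,w)\ge\tfrac12\bigl(\NN_J(v_+,w_+)+\NN_J(v_-,w_-)\bigr)-2\tau\norm v\norm w.
\]
\item For all $v,w\in\C^N$ and all unit vectors $\xi,\zeta\in\C^h$,
\[
  \NN_{\widehat J}(v,w)\ge\mu\bigl(1-4\norm{v-\xi}^2-4\norm{w-\zeta}^2\bigr).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
Since $\II(J)$ is finite-dimensional, the convergence in Proposition~\ref{pr:family}(ii) is uniform on bounded sets. So we can take $\widehat J=J_\delta$ with $\delta$ so small that (i) holds, that $\norm{E_\delta-W_-W_-^*}\le1/10$, and that $\Phi(X,Y)$ lies within $\tau$ of $\II(\widehat J)$ for all contractions $X,Y\in\II(J)$.

Choose contractions $X_\pm\in\II(J)$ with $\langle X_\pm v_\pm,w_\pm\rangle=\NN_J(v_\pm,w_\pm)$, and $Z\in\II(\widehat J)$ within $\tau$ of $\Phi(X_+,X_-)$. Then $\norm Z\le1+\tau$, so
\[
  (1+\tau)\NN_{\widehat J}(v,w)\ge\abs{\langle Zv,w\rangle}\ge\tfrac12\bigl(\NN_J(v_+,w_+)+\NN_J(v_-,w_-)\bigr)-\tau\norm v\norm w.
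\]
As $\NN_{\widehat J}(v,w)\le\norm v\norm w$, this gives (ii).

Let $\mathcal K$ be the compact set of vectors of $\C^N$ within distance $1/2$ of the unit sphere of $\C^h$. If $v\in\mathcal K$, then $\norm v\le3/2$, and $\norm{W_\pm^*v}\ge1/\sqrt2-1/2>1/5$ by \eqref{eq:fibers}. Thus, for $v,w\in\mathcal K$,
\[
  \norm{E_\delta v}\ge\norm{W_-^*v}-\tfrac3{20}>0,\qquad
  \norm{(I-E_\delta)w}\ge\norm{W_+^*w}-\tfrac3{20}>0.
\]
In other words, $v$ does not belong to $\ran\widehat J^h$ and $w$ is not orthogonal to it. By Lemma~\ref{le:block}, $\NN_{\widehat J}(v,w)>0$. Let $\mu>0$ be the minimum of $\NN_{\widehat J}$ on $\mathcal K\times\mathcal K$. Then (iii) holds when $\norm{v-\xi}\le1/2$ and $\norm{w-\zeta}\le1/2$, and in all other cases its right-hand side is negative.
\end{proof}

\section{A tridiagonal operator without invariant subspaces}
\label{sec:operator}

Iteration of Theorem~\ref{th:step} yields the main result. The limiting argument follows \cite{Claude,MG}.

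\begin{theorem}\label{th:main}
Let $A_0$ be any real Jacobi matrix. There is a bounded operator $\JJ$ on $\ell^2$ of the form \eqref{eq:operator}, with real non-zero weights, such that:
\begin{enumerate}[(i)]
\item The only closed invariant subspaces of $\JJ$ are $\{0\}$ and $\ell^2$.
\item The spectrum of $\JJ$ is $\{0\}$.
\item $A_0$ is a corner of $\JJ$, and infinitely many corners of $\JJ$ are nilpotent.
\end{enumerate}
\end{theorem}
\begin{proof}
Adding a row and a column if necessary, we may assume that $A_0$ has odd order. Apply Theorem~\ref{th:completion} to $\delta A_0$, evaluate at a small $\delta>0$ and divide by $\delta$. This gives a block $J_1$ having $A_0$ as a corner.

We define inductively blocks $J_n$ of orders $h_n$ and positive numbers $\tau_n,\mu_n$. Suppose that $J_n$ has been chosen, together with $\tau_m,\mu_m$ for $m<n$. The set
\[
  \mathcal Q_n:=\{q\in\C[z]:\ \deg q<h_n,\ q(0)=0,\ \norm{q(J_n)}\le1\}
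\]
is compact, because the minimal polynomial of $J_n$ is $z^{h_n}$, and every contraction in $\II(J_n)$ equals $q(J_n)$ for some $q\in\mathcal Q_n$. Choose $\tau_n>0$ so small that:
\begin{enumerate}[(a)]
\item $\tau_n\le\tau_{n-1}/2$ if $n>1$, and $\tau_n\le2^{-n-3}\mu_m$ for all $m<n$;
\item if $X,Y$ are operators on $\ell^2$ with $\norm Y\le\norm{J_n}$ and $\norm{X-Y}\le2\tau_n$, then
\[
  \norm{q(X)-q(Y)}\le\frac1n\quad\text{for all }q\in\mathcal Q_n,\qquad\text{and}\qquad\norm{X^{h_n}-Y^{h_n}}\le n^{-h_n}.
\]
\end{enumerate}
Let $J_{n+1}$ and $\mu_n$ be given by Theorem~\ref{th:step} applied to $J_n$ and $\tau_n$. Write $\Phi_n$ for the corresponding map $\Phi$, and $\NN_n$ for $\NN_{J_n}$.

Let $X$ be a matrix of order $h_n$. By \eqref{eq:mirror}, $X$ is a direct summand of $\Phi_n(X,X)$ in the canonical basis. Repeating this operation with $\Phi_{n+1},\Phi_{n+2},\dots$ we obtain an operator $\Psi_n(X)$ on $\ell^2$. It is a direct sum of copies of $X$, of $\widetilde X$ and of $0$, on consecutive groups of coordinates, and the first summand is $X$. The map $\Psi_n$ is linear, multiplicative and isometric, and $\Psi_n(X)=\Psi_{n+1}(\Phi_n(X,X))$. By Theorem~\ref{th:step}(i),
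\[
  \norm{\Psi_{n+1}(J_{n+1})-\Psi_n(J_n)}\le\tau_n.
\]
Hence $\Psi_n(J_n)$ converges in norm to an operator $\JJ$, and $\norm{\JJ-\Psi_n(J_n)}\le2\tau_n$. Each $J_n$ is a corner of all the later blocks, hence of $\JJ$. This shows that $\JJ$ has the form \eqref{eq:operator}, with real non-zero weights, and proves (iii). Since $\Psi_n(J_n)^{h_n}=0$, condition (b) gives $\norm{\JJ^{h_n}}^{1/h_n}\le1/n$, and (ii) follows.

We turn to (i). Fix $m$ and unit vectors $\xi,\zeta\in\C^{h_m}$. We claim that, for $n>m$ and $v,w\in\C^{h_n}$,
\begin{equation}\label{eq:lower}
  \NN_n(v,w)\ge\mu_m\bigl(1-4\norm{v-\xi}^2-4\norm{w-\zeta}^2\bigr)-2\norm v\norm w\sum_{k=m+1}^{n-1}\tau_k.
\end{equation}
For $n=m+1$ this is Theorem~\ref{th:step}(iii). Assume it for $n$ and let $v,w\in\C^{h_{n+1}}$. By \eqref{eq:fibers} and the Cauchy-Schwarz inequality,
\[
  \tfrac12\sum_\pm\norm{v_\pm-\xi}^2\le\norm{v-\xi}^2,\quad
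  \tfrac12\sum_\pm\norm{w_\pm-\zeta}^2\le\norm{w-\zeta}^2,\quad
  \tfrac12\sum_\pm\norm{v_\pm}\norm{w_\pm}\le\norm v\norm w.
\]
Averaging \eqref{eq:lower} over the two pairs $(v_\pm,w_\pm)$ and using Theorem~\ref{th:step}(ii), we obtain \eqref{eq:lower} for $n+1$.

Suppose now that $\JJ$ has a non-trivial closed invariant subspace. Take a unit vector $x$ in it and a unit vector $y$ orthogonal to it, so that $\langle q(\JJ)x,y\rangle=0$ for every polynomial $q$. Let $\Pi_n$ be the orthogonal projection onto $\C^{h_n}$. Choose $m$ and unit vectors $\xi,\zeta\in\C^{h_m}$ with $\norm{x-\xi}\le1/4$ and $\norm{y-\zeta}\le1/4$. By \eqref{eq:lower} and (a),
\begin{equation}\label{eq:positive}
  \NN_n(\Pi_nx,\Pi_ny)\ge\frac{\mu_m}2-\frac{\mu_m}4=\frac{\mu_m}4,\quad n>m.
\end{equation}
On the other hand, let $q\in\mathcal Q_n$. As $q(0)=0$, we have $q(\Psi_n(J_n))=\Psi_n(q(J_n))$, so (b) gives $\abs{\langle\Psi_n(q(J_n))x,y\rangle}\le1/n$. The operator $\Psi_n(q(J_n))$ is a contraction which commutes with $\Pi_n$ and acts as $q(J_n)$ on $\C^{h_n}$. Therefore
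\[
  \NN_n(\Pi_nx,\Pi_ny)\le\frac1n+\norm{x-\Pi_nx}\,\norm{y-\Pi_ny}\longrightarrow0.
\]
This contradicts \eqref{eq:positive}.
\end{proof}

\begin{remark}
By complexification, $\JJ$ has no non-trivial closed invariant subspace on the real space $\ell^2$ either. Conjugating by a diagonal matrix of signs, we may assume that $\alpha_k>0$ for all $k$. Then the operator obtained by replacing each $\beta_k$ with $\abs{\beta_k}$ does have invariant subspaces, by \cite{Grivaux}. So does $\JJ^2$, which preserves the parity of the indices.
\end{remark}

\section{Weighted Ces\`aro-Hardy operators and minimal invariant subspaces for the semigroup \texorpdfstring{$T(t)$}{T(t)}}
\label{sec:applications}

We end by returning to the operators of the introduction. Let $\JJ$ be given by Theorem~\ref{th:main}, multiplied by a constant so that $\norm\JJ\le1/2$. The description of the inverse of a tridiagonal matrix used below is classical, see \cite{GK}.

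\begin{corollary}\label{cor:cesaro}
There are real sequences $u,v,\tilde u,\tilde v$ such that both summands in \eqref{eq:green} are bounded on $\ell^2$, and their sum $G$ is an invertible operator without non-trivial closed invariant subspaces.
\end{corollary}
\begin{proof}
Let $G=(I-\JJ)^{-1}$. The Neumann series gives $\abs{G_{jk}}\le2^{1-\abs{j-k}}$, so the lower and upper triangular parts of $G$ are bounded.

Let $\JJ_{(j)}$ be the compression of $\JJ$ to the coordinates greater than $j$. For $k\le j$, let $g$ be the part of $Ge_k$ on these coordinates. The equation $(I-\JJ)Ge_k=e_k$ gives $(I-\JJ_{(j)})g=\alpha_jG_{jk}e_{j+1}$. Hence
\[
  G_{j+1,k}=\theta_jG_{jk},\qquad \theta_j:=\alpha_j\Bigl(1+\sum_{i\ge2}\langle\JJ_{(j)}^ie_{j+1},e_{j+1}\rangle\Bigr)\ne0.
\]
So $G_{jk}=u(j)v(k)$ for $k\le j$, with $u(j)=\theta_1\cdots\theta_{j-1}$ and $v(k)=G_{kk}/u(k)$. The same argument for the transpose shows that $G$ has the form \eqref{eq:green}.

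Finally, $I-G$ is quasinilpotent, so $I-\JJ=G^{-1}=\sum_{i\ge0}(I-G)^i$ in norm. Thus every closed subspace invariant under $G$ is invariant under $\JJ$.
\end{proof}

For fixed $t>0$, let $K_f$ be the closed span of $\{T(t)^jf:j\ge0\}$ in $L^2[0,1]$. It is proved in \cite[Section 7]{AMM} that $K_f$ contains an eigenfunction whenever $f(s)$ is asymptotic, as $s\to0^+$, to a non-zero multiple of $s^\gamma\log^ms$ with $\operatorname{Re}\gamma>-1/2$. The next result shows that smoothness and decay at the origin cannot replace this hypothesis. Its proof uses Rota's model \cite{Rota}, and it could also be run with another quasinilpotent counterexample written in Hessenberg form.

\begin{corollary}\label{cor:minimal}
For each $t>0$ there is a real function $f\in C^\infty[0,1]$, vanishing to infinite order at $0$, such that $K_f$ is an infinite-dimensional minimal invariant subspace of $T(t)$.
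\end{corollary}
\begin{proof}
Put $\Sigma g(s)=e^{t/2}g(e^ts)$ for $s<e^{-t}$, and $\Sigma g(s)=0$ otherwise. Then $\Sigma$ is an isometry of $L^2[0,1]$, $T(t)=e^{-t/2}\Sigma^*$, and $\ker\Sigma^*=L^2(e^{-t},1)$. By rescaling a fixed real bump function, choose unit vectors $\varphi_k\in C_c^\infty(e^{-t},1)$ supported on disjoint intervals of lengths comparable to $k^{-2}$. Then $\norm{\varphi_k^{(m)}}_\infty\le C_mk^{2m+1}$. Let $\Lambda$ be the isometry with $\Lambda e_k=\varphi_k$, and define
\[
  \Theta x=\sum_{j\ge0}\Sigma^j\Lambda\JJ^jx,\quad x\in\ell^2.
\]
The terms are orthogonal, so $\Theta$ is bounded and bounded below. Also $T(t)\Theta=e^{-t/2}\Theta\JJ$. By Theorem~\ref{th:main}, $\ran\Theta$ is an infinite-dimensional minimal invariant subspace of $T(t)$, and it equals $K_f$ for $f=\Theta e_1$.

Since $\JJ^je_1\in\C^{j+1}$, on the interval $(e^{-(j+1)t},e^{-jt})$ the function $f$ is a finite sum of disjoint bumps, and there
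\[
  \abs{f^{(m)}(s)}\le C_m\,e^{jt(m+1/2)}(j+1)^{2m+1}\norm{\JJ^j}.
\]
As $\norm{\JJ^j}^{1/j}\to0$, every derivative of $f$ tends to $0$ at the origin.
\end{proof}

\begin{remark}
Our proof uses that the decomposition into symmetric and antisymmetric vectors is orthogonal, and that the subdiagonal and the superdiagonal can be chosen independently. We do not know whether there are tridiagonal counterexamples on $\ell^p$ for $p\ne2$, or complex symmetric tridiagonal ones on $\ell^2$.
\end{remark}

\end{document}
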